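\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\goG}{\mathfrak{G}}
\newcommand{\goH}{\mathfrak{H}}
\newcommand{\goL}{\mathfrak{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\pf}{\noindent\emph{Proof} --- }
\newcommand{\epf}{\hfill $\square$\medskip}

\title{Covariant auxiliary fields for free supersymmetric theories in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract} --- \emph{We solve the Lorentz covariant auxiliary field problem for free massless theories in four dimensions, for any number $N$ of supersymmetries and any spins. The supersymmetry algebra can be closed off shell, covariantly, without central charges and with finitely many auxiliary fields, if and only if $N-1$ explicit rational numbers, which depend only on the spins of the fermions, are integers. In particular $n$ copies of the $N=4$ Maxwell multiplet have such a formulation exactly when $64$ divides $n$, and linearized $N=4$ supergravity with $n$ vector multiplets has one exactly when $n\equiv 6$ modulo $64$. The main point is the existence of the auxiliary fields. They are obtained from symmetric bilinear forms on equivariant vector bundles over the space of momenta.}

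\section{Introduction}

A supersymmetric field theory is usually first found in an \emph{on-shell} form: the action is invariant, but the transformations obey the supersymmetry algebra only on solutions of the field equations. One then looks for non propagating \emph{auxiliary} fields which make the algebra close on all configurations. Such fields are what is needed in order to write the theory in ordinary superspace. The problem of deciding when a finite and Lorentz covariant set of them exists goes back to the late 1970's. It is already present for free theories, and its best known instance is the $N=4$ Maxwell multiplet (see \cite{CGGG} for an account).

Two kinds of results are classical. Particular multiplets were completed one at a time, as in \cite{HNVP,HST}. Others were excluded by counting fermions \cite{SR,RT}; this is the case for a single $N=4$ Maxwell multiplet. A counting argument says nothing about a theory which passes the test. In this paper we prove that, in four dimensions, a signed count of fermions is the \emph{only} obstruction.

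\subsection{The criterion}

Consider a free theory of massless fields on $\R^{1,3}$ with $N$ on-shell supersymmetries, i.e. $4N$ real supercharges. Let $n_j$ be the number of Majorana fields of spin $j\in\{\frac12,\frac32,\dots\}$ and set, for $r\geq 1$,
\begin{equation}\label{cr}
 c_r:=\frac{4}{(2r)!}\sum_{j=\frac12,\frac32,\dots} n_j\; j^2\,(j^2-1)\,(j^2-4)\cdots\left(j^2-(r-1)^2\right).
\end{equation}
The following is stated precisely in Section \ref{sec2}.\\

\noindent\textbf{Theorem \ref{main}} --- \emph{The theory has a Lorentz covariant off-shell formulation with finitely many auxiliary fields and no central charges if and only if $c_1,\dots,c_{N-1}$ are integers. In this case the off-shell action can be chosen to be the original one plus a constant nondegenerate quadratic form in the auxiliary fields.}\\

For $n$ copies of the $N=4$ Maxwell multiplet $(c_1,c_2,c_3)=(2n,-n/8,n/64)$. Hence the obstruction of Siegel and Ro\v{c}ek disappears for $64$ copies, and for this theory all sixteen supercharges do close off shell. Other examples are given in Section \ref{sec6}.

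\subsection{The role of the signature}

At each real momentum the kinetic operator is a Hermitian form. Its signature, refined by helicity, can change only on the light cone, where the jump counts the physical states. The contribution of the auxiliary fields is constant, and for fermions this constant is zero. On the other hand, at a timelike momentum, off-shell closure makes the fields modulo gauge a Clifford module. Comparing the two facts gives the conditions $c_r\in\Z$.

For the converse we follow the three orbits of the complexified Lorentz group and dilations in momentum space. Off the light cone we choose a sum of massive multiplets with suitable signs. We extend it across the cone as a \emph{maximal} lattice; maximality removes all pairs of states of opposite norms and leaves exactly the prescribed particles. The auxiliary sector is then a vector bundle on the nonzero momenta. It describes local fields only if it extends to the origin as a free module, and we achieve this by a supersymmetric surgery on its cohomology.

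\subsection{Further comments}

\subsubsection{Earlier work}
The idea of counting fermions, the auxiliary ones cancelling in pairs, is due to Siegel and Ro\v{c}ek \cite{SR} and to Rivelles and Taylor \cite{RT}. Our proof of necessity is a version of it. Among the known positive results, the relaxed hypermultiplet \cite{HST} and linearized ten-dimensional supergravity \cite{HNVP}, which reduces to $N=4$ supergravity with six vector multiplets, agree with (\ref{cr}).

For the maximal vector multiplet \cite{BSS}, earlier constructions give up one of the requirements. They use a central charge \cite{SSW}, or infinitely many fields and twelve supercharges \cite{GIKOS}, or nine supercharges and a broken Lorentz group \cite{Berk,Evans,BBBM}, or an enlarged multiplet \cite{Faux}. Bounds for auxiliary fields added to the given fermion variations are studied in \cite{BV}. To our knowledge neither a general sufficient condition nor a finite covariant formulation, without central charges, of a theory of $N=4$ vector multiplets alone has appeared.

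The algebraic tools are adapted from the theory of quadratic forms: maximal lattices and residue forms \cite{MH}, algebraic surgery \cite{Ran}, and the study of symmetric bundles on projective and punctured affine spaces through their cohomology \cite{Ara,BG}.

\subsubsection{Perspectives}
All our results concern free theories. The construction is not required to respect the R-symmetry or the orthogonal group which mixes identical multiplets, and it does not provide an off-shell non abelian $N=4$ theory. It is also an existence proof: finding the smallest set of auxiliary fields for $64$ Maxwell multiplets remains open.

\subsection{Content of this paper}
Section \ref{sec2} contains the definitions and the precise statement. In Section \ref{sec3} we set up notations and prove some lemmas on signatures. Necessity is proved in Section \ref{sec4} and sufficiency in Section \ref{sec5}. Section \ref{sec6} is devoted to examples.

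\section{Generalities on free supersymmetric theories}\label{sec2}

\subsection{Actions and supersymmetries}
We identify momenta with Hermitian $2\times2$ matrices $p$ and we set $q:=\det p$. The space of supercharges is $S:=(\C^2)^N$, viewed as a real vector space, with the quadratic forms
\[
 \Gamma_p(v):=\sum_{k=1}^N v_k^\dagger\, p\, v_k .
\]
The group $\goL:=SL(2,\C)$ acts naturally on $S$ and by $p\mapsto (g^\dagger)^{-1}pg^{-1}$ on momenta. Fields take values in a finite dimensional real representation $V$ of $\goL$. We denote by $\varepsilon$ the action of $-1\in\goL$. Bosons $\phi$ and fermions $\psi$ correspond to $\varepsilon=1$ and $\varepsilon=-1$.

A quadratic action and a linear supersymmetry with odd parameter $\eta$ have the form
\[
 \int \tfrac12\,\phi\cdot L_0\phi+\tfrac i2\,\psi\cdot L_1\psi,\qquad
 \phi\mapsto \phi+i\eta M'_v\psi,\quad \psi\mapsto\psi-\eta M_v\phi ,
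\]
where $L_0,L_1,M_v,M_v'$ are real differential operators with constant coefficients, of any order, and the last two are linear in $v\in S$. We use their symbols
\[
 K(p):=L_0(ip)\oplus(-i)L_1(ip),\qquad Q_v(p):=e^{-i\pi/4}(M_v+M'_v)(ip).
\]
Then $K(p)$ is a Hermitian form on $V\otimes\C$ and the reality of the operators reads
\begin{equation}\label{reality}
 \overline{K(p)}=\varepsilon K(-p),\qquad \overline{Q_v(p)}=iQ_v(-p).
\end{equation}
The invariance of the action reads $KQ_v=Q_v^\dagger K$, and the supersymmetry algebra without central charges is $Q_v^2=\Gamma_p(v)$. \emph{Covariant} means $\goL$-equivariant.

\subsection{Homogeneous theories}\label{homog}
In order to include dimensional analysis we use the connected reductive real algebraic group
\[
 \goG:=\{g\in GL(2,\C)\,;\ \det g\in\R^*\},
\]
which acts on $S$ and on momenta by the same formulas. An algebraic representation of $\goG$ is a representation of $\goL$ with a grading by integers $d$, the weights of the real scalars, such that $\varepsilon=(-1)^d$. Let $R$ be the ring of real polynomials in $p$. Then $S$ has weight $1$ and the coordinates of $p$ have weight $2$.

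Let $V$ be a $\goG$-module, with a basis of vectors of weights $d_a$. We say that $(K,Q)$ is \emph{homogeneous} if $K_{ab}$ and $(Q_v)_{ab}$ are homogeneous polynomials of degrees $\frac12(d_a+d_b)$ and $\frac12(1+d_b-d_a)$ respectively. Then (\ref{reality}) says exactly that both matrices become real when their $(a,b)$ entries are multiplied by $e^{i\pi(d_a-d_b)/4}$, which is a unitary change of basis commuting with $\goL$.

Hence a covariant homogeneous pair with $KQ_v=Q_v^\dagger K$ is the same thing as a $\goG$-invariant symmetric $R$-bilinear form $b$ on $R\otimes V$, together with $b$-selfadjoint operators depending linearly and $\goG$-equivariantly on $v$. We still denote the latter by $Q_v$.

\subsection{Massless theories}
We will use the circle $\T:=\{\hbox{diag}(z,z^{-1});\,|z|=1\}$ and the $\T$-fixed momenta
\[
 p(\tau):=\hbox{diag}(1,\tau),\qquad p_+:=p(1),\quad p_0:=p(0),\quad p_-:=p(-1),
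\]
the last three being respectively timelike, null and spacelike.

\begin{defi}\label{massless}
A \textbf{massless theory} is a covariant homogeneous triple $(V,b,Q)$, with $Q_v$ selfadjoint, which has the following properties.
\begin{enumerate}
\item[(i)] \emph{(Gauge invariance.)} There are a $\goG$-module $V'$ and an equivariant map $\delta:R\otimes V'\to R\otimes V$, injective at every complex $p\neq0$, such that $b$ descends to $E_0:=\hbox{\emph{coker}}\,\delta$ and is nondegenerate on it where $q\neq0$.
\item[(ii)] \emph{(Unitarity.)} Let $b_0$ be the inverse form (the propagator) on the module of conserved currents $J_0:=\hbox{\emph{Hom}}_R(E_0,R)$. Then $qb_0$ is polynomial and is positive semidefinite at $p_0$.
\item[(iii)] \emph{(On-shell closure.)} $Q_v^2-\Gamma_p(v)=\delta\alpha_v+\beta_v b$ for some polynomial matrices $\alpha_v,\beta_v$.
\end{enumerate}
\end{defi}

The \emph{space of states} is the quotient of the fiber of $J_0$ at $p_0$ by the kernel of $qb_0$. We write its $\T$-character as
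\[
 \chi(z)=\sum_{h\in\frac12\Z}n_{|h|}\,z^{2h}.
\]
This defines the numbers $n_j$ in (\ref{cr}). We denote by $f$ the odd part of $\chi$. It is an odd polynomial with integer coefficients in
\[
 s:=z+z^{-1}.
\]

Properties (i) and (ii) hold for any finite sum of the usual massless fields: scalar, Majorana, Maxwell, Rarita--Schwinger, Fierz--Pauli and their higher spin analogues \cite{Fr,FF}. Bosons have weight $2$ and fermions weight $1$, the map $\delta$ is the symmetrized product by $p$, and a real field of spin $j>0$ contributes $z^{2j}+z^{-2j}$ to $\chi$. So the definition covers the free vector and matter multiplets and the linearized Poincar\'e supergravities.

\subsection{Off-shell completions}
\begin{defi}\label{completion}
An \textbf{off-shell completion} of a massless theory consists of a finite dimensional real representation $A$ of $\goL$, a covariant Hermitian symbol $K_A$ on $A$ with a polynomial inverse and covariant symbols $\widehat Q_v$ on $V\oplus A$, satisfying (\ref{reality}), such that, for $\widehat K:=K\oplus K_A$,
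\begin{equation}\label{closure}
 \widehat K\widehat Q_v=\widehat Q_v^\dagger\widehat K,\qquad
 \widehat K\left(\widehat Q_v^2-\Gamma_p(v)\right)=0 .
\end{equation}
\end{defi}
The second relation says that the algebra closes up to gauge transformations, without use of the field equations. No homogeneity is required. An action in which the auxiliary fields mix with the physical ones takes the form $K\oplus K_A$ after completing the square, which is a local change of fields.

\begin{theo}\label{main}
For a massless theory with $N$ supersymmetries the following are equivalent:
\begin{enumerate}
\item[(a)] the theory has an off-shell completion;
\item[(b)] $2f$ is the odd part of a polynomial in $(s+2)^N\Z[s]$;
\item[(c)] $c_1,\dots,c_{N-1}$ are integers.
\end{enumerate}
If they hold, the completion can be chosen homogeneous, with $K_A$ constant, and such that the $V\to V$ block of $\widehat Q_v$ equals $Q_v$ up to gauge transformations and terms proportional to the field equations.
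\end{theo}

\section{Notations, conventions and some useful results}\label{sec3}

\subsection{Equivariant sheaves}\label{sheaves}
Let $X$ be the real algebraic variety of nonzero momenta and $\cO$ its structure sheaf. Sheaves, maps and forms are always $\goG$-equivariant. The variety $X$ is the union of two orbits,
\[
 \Omega:=\{q\neq0\}=\goG/\goH_+\quad\hbox{and}\quad C:=\{q=0\}\setminus\{0\}=\goG/\goH_0,
\]
where the stabilizers of $p_+$ and $p_0$ are
\[
 \goH_+=\{g\in U(2);\ \det g=\pm1\},\quad
 \goH_0=\left\{\begin{pmatrix}z&0\\ w&rz^{-1}\end{pmatrix};\ |z|=1,\ r\in\R^*,\ w\in\C\right\}.
\]
Taking the fiber at $p_+$ or $p_0$ identifies equivariant coherent sheaves on these orbits with algebraic representations of the stabilizers. Both components of the algebraic group $\goH_+$ have real points, so its algebraic representations are just the continuous representations of the compact group above.

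We have $H^0(X,\cO)=R$ and $H^1(X,\cO)=H^2(X,\cO)=0$. We will use local duality and Horrocks' criterion \cite{Hor} in the following form.
\begin{quote}
\textbf{(H)} If $H$ is locally free of finite rank on $X$, then $H^1(X,H)$ is finite dimensional and dual to $H^2(X,H^\vee)$. If $H^1(X,H)=H^2(X,H)=0$, then $H^0(X,H)$ is a free $R$-module.
\end{quote}
Since $\goG$ is reductive, this free module is $R\otimes A$ for some $\goG$-module $A$.

By Definition \ref{massless}(i), $E_0$ is locally free on $X$ and has a free resolution of length one. Thus it has depth at least $3$ at the origin and
\begin{equation}\label{E0}
 H^0(X,E_0)=E_0,\qquad H^1(X,E_0)=0 .
\end{equation}
In particular $E_0$ is torsion free, so that the kernel of $b$ is the image of $\delta$ and $Q_v$ acts on $E_0$.

\subsection{Lattices and multiplets}
Let $U$ be the Clifford algebra generated over $R$ by $S$, with the relations $v^2=\Gamma_p(v)$. Antisymmetrized products identify it with the free module $R\otimes\Lambda S$. Let $u\mapsto u^*$ be the anti-involution which fixes $R$ and $S$. A bilinear form on a $U$-module is \emph{supersymmetric} if $b(ux,y)=b(x,u^*y)$.

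A \emph{multiplet} is a vector bundle $\cW$ on $\Omega$ with an action of $U$ and a nondegenerate symmetric form which is supersymmetric.

A \emph{lattice} is a locally free sheaf $E$ on $X$ with a symmetric form $b:E\times E\to\cO$ which is nondegenerate on $\Omega$. Its dual is identified with
\[
 J:=\{x\in E[1/q]\,;\ b(x,E)\subset\cO\}\supset E .
\]
Its \emph{discriminant} is $D(E):=J/E$, endowed with the nondegenerate form $\lambda:=b$ mod $\cO$, with values in $\cO[1/q]/\cO$. The lattice is \emph{unimodular} if $D(E)=0$, and is a \emph{$U$-lattice} if $U$ acts on it and $b$ is supersymmetric.

The sheaf $E_0$ is a lattice, in general not a $U$-lattice. However, by Definition \ref{massless}(iii), $Q_v^2-\Gamma_p(v)$ maps $J_0$ into $E_0$. Hence $U$ acts on
\[
 D_0:=D(E_0),
\]
and the form $\lambda$ on $D_0$ is supersymmetric. Moreover $qD_0=0$, and the fiber of $(D_0,q\lambda)$ at $p_0$ is the space of states, which is positive definite.

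\subsection{Signature characters}
Let a compact group preserve a nondegenerate Hermitian or real symmetric form. The space is an orthogonal sum of a positive and a negative invariant subspace, and the \emph{signature character} is the difference of their characters. It is constant in continuous nondegenerate families. For a real representation of $\T$ it is a Laurent polynomial which is symmetric under $z\mapsto z^{-1}$. For a lattice or a multiplet we denote by $\sigma_\pm$ the signature characters of $\T$ on the fibers at $p_\pm$.

Let $\Delta:=\Lambda_\C S$ be the Fock space, on which $v\in S$ acts by exterior plus interior product. It is the irreducible complex Clifford module of $(S,\Gamma_{p_+})$. The group $U(2)$ acts on it, and its $\T$-character is $(1+z)^N(1+z^{-1})^N=(s+2)^N$.

\begin{lemm}\label{rest}
Let $Z$ be a complex Clifford module of $(S,\Gamma_{p_+})$ with a compatible action of $SU(2)$ and an invariant nondegenerate Hermitian form for which $S$ is selfadjoint. Then its signature character belongs to $(s+2)^N\Z[s]$.
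\end{lemm}
\pf The complexified Clifford algebra is $\hbox{End}\,\Delta$. Hence $Z=\Delta\otimes Z'$, where $Z'$ is a representation of $SU(2)$, and the form is the product of the positive form of $\Delta$ by an invariant form on $Z'$. The virtual characters of $SU(2)$ form the ring $\Z[s]$.\epf

\begin{lemm}\label{spacelike}
For any lattice or multiplet the odd part of $\sigma_-$ vanishes.
\end{lemm}
\pf Let $\iota$ be the complex point of $\goG$ obtained by evaluating the real cocharacter $t\mapsto t\cdot1$ at $t=\sqrt{-1}$. It acts by $-1$ on momenta and its conjugate is $(-1)\iota$. Let $\varrho\in SU(2)$ be a rotation of angle $\pi$ which maps $p_-$ to $-p_-$; it inverts $\T$. Then $\iota\varrho$ fixes $p_-$ and acts on the complexified fiber by an operator $\theta$ which preserves the complex bilinear form and satisfies $\overline\theta=\varepsilon\theta$. On the fermionic part $\theta$ is therefore $\sqrt{-1}$ times a real operator, which reverses the sign of the form and inverts $\T$. As $\sigma_-$ is symmetric, its odd part equals its own opposite.\epf

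\begin{lemm}\label{jump}
Let $E$ be a lattice such that $qD(E)=0$. Then $q\lambda$ is nondegenerate on the fiber of $D(E)$ at $p_0$ and its signature character is $\frac12(\sigma_+-\sigma_-)$.
\end{lemm}
\pf Restrict $E$ to the line $p(\tau)$, on which $q=\tau$. Near $\tau=0$ choose a $\T$-invariant subbundle whose fiber at $0$ is complementary to the kernel of $b$, and split it off orthogonally. We get $b=b'(\tau)\oplus\tau b''(\tau)$ with $b'(0)$ invertible. Since $\tau b^{-1}$ is regular, $b''(0)$ is also invertible, and the form $q\lambda$ on the fiber is $b''(0)^{-1}$. The signature characters of $b$ for $\tau>0$ and for $\tau<0$ are the sum and the difference of those of $b'(0)$ and $b''(0)$.\epf

Consider now a sheaf $D$ on $C$ with an action of $U$ and a nondegenerate symmetric form with values in $q^{-1}\cO/\cO$ which is supersymmetric. We call it \emph{anisotropic} if it has no nonzero totally isotropic $U$-subsheaf. For instance $D_0$ is anisotropic, by positivity.

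\begin{lemm}\label{aniso}
An anisotropic $D$ is determined, up to a $U$-linear isometry, by the signature character of its fiber at $p_0$. This character is divisible by $(1+z)^N$.
\end{lemm}
\pf The fiber $Z$ is a module over $\goH_0$ and over the Clifford algebra of $\Gamma_{p_0}$, and $\goH_0$ preserves the form $q\lambda$ up to a fixed character. For any submodule $Z'$ the intersection $Z'\cap Z'^\perp$ is an isotropic submodule, hence is zero. So $Z$ is an orthogonal sum of simple modules.

The radical $S_-$ of $\Gamma_{p_0}$ generates a nilpotent $\goH_0$-stable ideal, so it acts by zero on each of them. The unipotent radical of $\goH_0$ acts trivially on $S/S_-$; its fixed vectors in a simple module thus form a nonzero submodule, and it acts trivially as well. The elements $\hbox{diag}(1,r)$ then commute with everything. They act on each simple summand by an algebraic character, which is imposed by the nondegeneracy of the form.

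What remains is the action of $\T$ and of the Clifford algebra of the Euclidean space $S/S_-=\C^N$. Together, $\T$ and the unit vectors generate a compact group. So each simple real module has an invariant positive form, and all its invariant symmetric forms are multiples of this one. The same simple module cannot occur in $Z$ with both signs, since a diagonal would be isotropic. Lastly the simple complex modules are $\Lambda_\C(\C^N)\otimes z^k$, $k\in\Z$, and their characters $z^k(1+z)^N$ are linearly independent. Hence the signature character determines the multiplicity and the sign of each simple real module.\epf

\subsection{The arithmetic condition}
\begin{lemm}\label{arith}
Conditions (b) and (c) of Theorem \ref{main} are equivalent.
\end{lemm}
\pf Set $x:=s^2-4$ and write $f=s\,g(x)$. The integer polynomials with odd part $2f$ are the $e(x)+2s\,g(x)$, with $e\in\Z[x]$. Near $s=-2$, $x$ is a local coordinate and $s=-\sqrt{4+x}$. Such a polynomial is thus divisible by $(s+2)^N$ if and only if
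\[
 e(x)\equiv 2\sqrt{4+x}\;g(x)\quad\hbox{mod }x^N .
\]
So (b) means that the Taylor coefficients of order less than $N$ of the right hand side are integers. For $z=e^t$ we have $x=4\sinh^2t$, and this right hand side is $4\sum_jn_j\cosh(2jt)$, the sum being over fermions. As a function of $x$, $y=\cosh(2jt)$ satisfies $x(x+4)y''+(x+2)y'=j^2y$. Its coefficients obey $y_0=1$ and $(2r+1)(2r+2)y_{r+1}=(j^2-r^2)y_r$. Hence
\begin{equation}\label{series}
 2\sqrt{4+x}\;g(x)=4\sum_jn_j+\sum_{r\geq1}c_r\,x^r ,
\end{equation}
and the lemma follows.\epf

\section{The obstruction}\label{sec4}
We prove that (a) implies (b). Let an off-shell completion be given. By (\ref{closure}) the quotient of $(V\oplus A)\otimes\C$ by the kernel of $\widehat K(p_+)$ satisfies the hypotheses of Lemma \ref{rest}. Thus, if $\sigma_A$ is the signature character of $K_A(p_+)$,
\[
 P:=\sigma_+(E_0)+\sigma_A\ \in\ (s+2)^N\Z[s].
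\]
By Lemma \ref{jump}, $\sigma_+(E_0)=2\chi+\sigma_-(E_0)$. By Lemma \ref{spacelike} its odd part is $2f$.

It remains to see that the auxiliary fermions cancel. The forms $K_A(tp_+)$, for $0\leq t\leq1$, are nondegenerate and $SU(2)$-invariant, so $\sigma_A$ can be computed at $p=0$. There (\ref{reality}) shows that complex conjugation exchanges positive and negative subspaces of fermions. Since the characters of $SU(2)$ are real, the odd part of $\sigma_A$ is zero. Hence the odd part of $P$ is $2f$.\epf

\section{Construction of the auxiliary fields}\label{sec5}
In this section we assume (b) and we construct a completion.

\subsection{Off the light cone}
\begin{lemm}\label{basic}
For each integer $m\geq N$ there is a multiplet $\cW_m$, positive definite at $p_+$, such that the leading term of $\sigma_+(\cW_m)$ is $z^m$ if $m$ is even and $2z^m$ if $m$ is odd. If $m$ is even the leading term of $\sigma_-(\cW_m)$ is $\pm z^m$.
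\end{lemm}
\pf By \S\ref{sheaves} it suffices to construct the fiber at $p_+$. Let
\[
 Z:=\Delta\otimes\hbox{Sym}^{m-N}\C^2 .
\]
This is an irreducible unitary module over $\goH_+$ and the Clifford algebra, in which the highest spin $m/2$ occurs once. If $m$ is odd we take the underlying real module, with the real part of the Hermitian form.

The conjugate of $\Delta$ is $\Delta\otimes\det^{-N}$, so the conjugate of $Z$ is $Z\otimes\det^{-m}$. If $m$ is even, $\det^m=1$ on $\goH_+$ and $Z$ has a real or a quaternionic structure. It is real, because the representation of integer spin $m/2$ is of real type and occurs once. We take the real form of $Z$.

The $\T$-character of the fiber at $p(\tau)$ does not depend on $\tau\in\C^*$. For $m$ even the highest weight $z^m$ has therefore multiplicity one at $p_-$ too, which gives the last assertion.\epf

\subsection{Across the light cone}
For a multiplet $\cW$ we set $\hbox{res}\,\cW:=\frac12(\sigma_+(\cW)-\sigma_-(\cW))$.

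\begin{lemm}\label{maximal}
Any multiplet $\cW$ extends to a $U$-lattice $E$ such that $qD(E)=0$ and $D(E)$ is anisotropic. Consequently $\hbox{\emph{res}}\,\cW$ has integer coefficients and is divisible by $(1+z)^N$.
\end{lemm}
\pf Take a finite dimensional $\goG$-stable space of sections which generates $\cW$, multiply it by a large power of $q$ and take the $U$-module that it spans. We get a $\goG$-stable $U$-submodule of $H^0(\Omega,\cW)$ on which $b$ takes values in $R$. Any larger module with these properties lies in its dual, which is finitely generated. So there is a maximal one, $E$.

The form is also $R$-valued on the double dual of $E$, so $E$ is reflexive. The locus where $E$ is not locally free is then $\goG$-stable and of codimension at least $3$. Hence it does not meet $X$, and $E$ is a $U$-lattice.

If $D(E)$ had a nonzero isotropic $U$-subsheaf, the sections over $X$ of its inverse image in $J$ would contradict maximality, because $X$ is quasi-affine and $H^0(X,\cO)=R$. Let $k$ be the least integer such that $q^kD(E)=0$. If $k\geq2$, then $q^{k-1}D(E)$ is such a subsheaf. So $qD(E)=0$ and $D(E)$ is anisotropic. The last assertion follows from Lemmas \ref{jump} and \ref{aniso}.\epf

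\begin{prop}\label{step1}
There exist a $U$-lattice $E$ and a $U$-linear isometry $D(E)\simeq D_0$.
\end{prop}
\pf By Lemmas \ref{jump}, \ref{aniso} and \ref{maximal} it suffices to find a multiplet with $\hbox{res}\,\cW=\chi$. We may form integer combinations of multiplets, by taking orthogonal sums and changing the signs of forms.

Let $\mathcal P$ be the group of polynomials in $(s+2)^N\Z[s]$ whose odd part is divisible by $2$. For any multiplet, Lemma \ref{spacelike} shows that the odd part of $\sigma_+$ is twice that of $\hbox{res}\,\cW$. So $\sigma_+\in\mathcal P$, by Lemmas \ref{rest} and \ref{maximal}. A nonzero element of $\mathcal P$ has degree $m\geq N$, and its leading coefficient is even if $m$ is odd. By induction on the degree the $\sigma_+(\cW_m)$ generate $\mathcal P$. By (b) there is thus a multiplet $\cW$ such that the odd part of $\hbox{res}\,\cW$ is $f$.

The difference $\chi-\hbox{res}\,\cW$ belongs to the group $\mathcal P'$ of even symmetric integer Laurent polynomials divisible by $(1+z)^N$. Being even, a nonzero element of $\mathcal P'$ is divisible by $(1-z^2)^N$. Being symmetric, it has a leading exponent $m\geq N$, which is even. For such an $m$ consider the multiplet
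\[
 \cW'_m:=(\cW_m,b)\oplus(\cW_m\otimes\det,\,-qb),
\]
where the twist by the character $\det$ of $\goG$ makes the second form invariant. We have $\sigma_+(\cW'_m)=0$ and $\sigma_-(\cW_m')=2\sigma_-(\cW_m)$. Hence $\hbox{res}\,\cW'_m=-\sigma_-(\cW_m)$ belongs to $\mathcal P'$ and has leading term $\pm z^m$. These elements generate $\mathcal P'$, and adding a combination of the $\cW'_m$ to $\cW$ gives $\hbox{res}\,\cW=\chi$.\epf

\subsection{Splitting off the physical fields}
The lattice $E$ has the right states, but it does not yet contain the given fields. We say that a $U$-lattice $E'$ \emph{contains the theory} if it has an orthogonal decomposition
\[
 E'=E_0\oplus H,\qquad H\hbox{ unimodular},
\]
such that the resulting identification $D(E')=D_0$ is $U$-linear. The summands are not assumed to be stable by $U$.

\begin{prop}\label{step2}
There exists a $U$-lattice which contains the theory.
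\end{prop}
\pf Let $E$ be given by Proposition \ref{step1} and let $J$ be its dual. Denote by $\pi:J\to D_0$ and $\pi_0:J_0\to D_0$ the projections. Let $\rho:U\to\hbox{End}\,J_0$ be the $R$-linear map which sends an antisymmetrized product of vectors of $S$ to the antisymmetrized product of the corresponding operators $Q_v$. Then $\rho(1)=1$, $\rho(u^*)$ is the $b_0$-adjoint of $\rho(u)$, and $\rho(u)$ induces the action of $u$ on $D_0$. On the locally free sheaf $J_1:=U\otimes_RJ_0$ define
\[
 \pi_1(u\otimes j):=u\,\pi_0j,\qquad b_1(u\otimes j,u'\otimes j'):=b_0\left(j,\rho(u^*u')j'\right).
\]
The map $\pi_1$ is $U$-linear, the form $b_1$ is symmetric and supersymmetric, and $b_1\equiv\lambda(\pi_1\cdot,\pi_1\cdot)$ modulo $\cO$.

Let $U$ act on duals by $(u\varphi)(y)=\varphi(u^*y)$ and set
\[
 J':=\left\{(x,y,\varphi)\in J\oplus J_1\oplus J_1^\vee[1/q]\ ;\ \varphi\equiv\lambda(\pi x,\pi_1\cdot)\ \hbox{ mod }\cO\right\},
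\]
\[
 b'\left((x,y,\varphi),(x',y',\varphi')\right):=b(x,x')+b_1(y,y')+\varphi(y')+\varphi'(y).
\]
The sheaf $J'$ is a $U$-module and is locally free, being an extension of $J\oplus J_1$ by $J_1^\vee$. The form $b'$ is supersymmetric and nondegenerate on $\Omega$. If $\pi'(x,y,\varphi):=\pi x+\pi_1y$, then $b'\equiv\lambda(\pi'\cdot,\pi'\cdot)$ modulo $\cO$.

We claim that $E':=\ker\pi'$ is the dual of $J'$. It is clearly contained in it. Conversely assume that $(x,y,\varphi)\in J'[1/q]$ pairs regularly with $J'$. Pairing with $J_1^\vee$ gives $y\in J_1$, and pairing with $E$ gives $x\in J$. Pairing with the elements $(x',0,\varphi')$ then gives $\lambda(\pi x+\pi_1y,\cdot)=0$, so that $\pi x+\pi_1y=0$. Pairing with the elements $(0,y',0)$ gives $\varphi\equiv-\lambda(\pi_1y,\pi_1\cdot)=\lambda(\pi x,\pi_1\cdot)$. This proves the claim. Hence $E'$ is a $U$-lattice and $\pi'$ identifies $D(E')$ with $D_0$.

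The map $j\mapsto(0,1\otimes j,0)$ embeds $J_0$ isometrically in $J'$, and $\pi'$ restricts to $\pi_0$. Let $\xi$ be a local section of $J'$ and choose $j\in J_0$ such that $\pi_0j=\pi'\xi$. Then $\xi-j\in E'$, so the restriction of $b'(\xi-j,\cdot)$ to $J_0$ is regular and is represented by some $e\in E_0$. The section $\xi-j-e$ lies in $E'$ and is orthogonal to $J_0$. Thus, if $H$ is the orthogonal of $J_0$ in $J'$, we have $J'=J_0\oplus H$ and $E'=E_0\oplus H$. As $J'$ is the dual of $E'$, $H$ is unimodular.\epf

\subsection{At the origin}
The bundle $H$ need not be trivial, and we cannot modify it separately because it is not stable by $U$. We therefore operate on the whole of $E'$ and use (\ref{E0}) to check that $E_0$ is not affected.

\begin{prop}\label{step3}
There exists a $U$-lattice $E''=E_0\oplus H''$ which contains the theory and such that $H^0(X,H'')$ is free.
\end{prop}
\pf Let $E'=E_0\oplus H$ be given by Proposition \ref{step2}. By (H) and (\ref{E0}),
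\[
 W:=H^1(X,E')=H^1(X,H)
\]
is a finite dimensional $\goG$-module. Let $F$ be the sheaf defined by $U\otimes_\R W$. It is free over $\cO$. We endow $E'\oplus F\oplus F^\vee$ with the sum of $b'$ and of the hyperbolic form $\varphi(y')+\varphi'(y)$. This is a $U$-lattice with discriminant $D_0$.\medskip

\noindent\emph{Step 1: a group of isometries} --- For $e:F\to E'$ with adjoint $e^*:E'\to F^\vee$ and for $c:F\to F^\vee$ skewsymmetric, the Eichler transformation
\[
 \gamma(e,c)(x,y,\varphi):=\left(x+ey,\ y,\ \varphi-e^*x-\tfrac12e^*ey+cy\right)
\]
is an isometry which acts trivially on the discriminant, and
\begin{equation}\label{heis}
 \gamma(e,c)\,\gamma(e',c')=\gamma\left(e+e',\ c+c'+\tfrac12(e'^*e-e^*e')\right).
\end{equation}
It commutes with $U$ if $e$ and $c$ do. The sheaf $\mathcal Z$ of $U$-linear skewsymmetric maps $c$ is a direct summand of the free sheaf $\Hom_U(F,F^\vee)=W^*\otimes F^\vee$. So $H^2(X,\mathcal Z)=0$.\medskip

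\noindent\emph{Step 2: twisting} --- We need equivariant cocycles. Let $Y$ be the affine variety of pairs $(p,\ell)$, where $\ell$ is a linear form on momenta such that $\ell(p)=1$. The projection $Y\to X$ is an equivariant, Zariski locally trivial bundle of affine spaces and all its fiber powers are affine. So the \v{C}ech complex of this covering computes the cohomology of coherent sheaves on $X$. Since $\goG$ is reductive, invariant classes are represented by invariant cocycles and invariant coboundaries have invariant primitives.

Let $e$ be an invariant $1$-cocycle representing the identity in
\[
 H^1\left(X,\Hom_U(F,E')\right)=W^*\otimes W .
\]
By (\ref{heis}), $\gamma(e,c)$ is a cocycle if
\[
 c_{02}-c_{01}-c_{12}=\tfrac12\left(e_{12}^*e_{01}-e_{01}^*e_{12}\right).
\]
The right hand side is an invariant $2$-cocycle with values in $\mathcal Z$, so this equation has an invariant solution $c$. Let $E''$ be obtained by twisting $E'\oplus F\oplus F^\vee$ by $\gamma(e,c)$. It is a $U$-lattice with discriminant $D_0$.\medskip

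\noindent\emph{Step 3: the decomposition} --- We now forget the action of $U$ and write $e=e^0+e^H$ according to $E'=E_0\oplus H$. By (\ref{E0}), $H^1(X,\Hom_\cO(F,E_0))=0$, so $e^0$ is the coboundary of an invariant cochain $a$. By changing the trivialization on $Y$ by $\gamma(\pm a,0)$ we replace our cocycle by one of the form $\gamma(e^H,c')$. The latter fixes $E_0$ and preserves $H\oplus F\oplus F^\vee$. Hence $E''=E_0\oplus H''$, where $H''$ is the twist of $H\oplus F\oplus F^\vee$ and is unimodular. The identification of the discriminant is unchanged, so $E''$ contains the theory.

By construction there are exact sequences
\[
 0\to F^\vee\to H''\to \widetilde H\to0,\qquad 0\to H\to\widetilde H\to F\to0,
\]
and the class of the second one is that of $e^H$. Its connecting map $H^0(X,F)\to H^1(X,H)=W$ sends $1\otimes w$ to $\pm w$, so it is onto. Since $H^1(X,F)=H^1(X,F^\vee)=0$, we obtain $H^1(X,\widetilde H)=0$ and then $H^1(X,H'')=0$. But $H''$ is isomorphic to its dual. By (H), $H^2(X,H'')=0$ and $H^0(X,H'')$ is free.\epf

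\subsection{Conclusion}
By taking sections in Proposition \ref{step3} we obtain an action of $U$ on $E_0\oplus(R\otimes A)$, for some $\goG$-module $A$, and a supersymmetric form $b\oplus b_A$, where $b_A$ is unimodular.

We first make $b_A$ constant. Write $b_A=b_A(0)(1+\nu)$. The operator $\nu$ is equivariant, selfadjoint for $b_A(0)$ and zero at $p=0$. It strictly lowers the weights of the generators, so it is nilpotent. The polynomial change of fields $(1+\nu)^{1/2}$ transforms $b_A$ into $b_A(0)$.

Since $\goG$ is reductive, the action of $S$ lifts to equivariant operators $\widehat Q_v$ on the free module $R\otimes(V\oplus A)$. They are selfadjoint, and $\widehat Q_v^2-\Gamma_p(v)$ takes values in the image of $\delta$. Through \S\ref{homog} these data give real differential operators which satisfy (\ref{closure}). This proves (a).

Lastly we compare with $Q_v$. The $V\to V$ block of $\widehat Q_v$ and $Q_v$ induce the same operator on $D_0$. Their difference, as an endomorphism of $E_0$, is therefore the restriction of a map $\beta:J_0\to E_0$. The quotient $(R\otimes V^*)/J_0$ is the image of the transpose of $\delta$, and by Definition \ref{massless}(i) the cokernel $L$ of this transpose has finite length. The obstruction to extending $\beta$ to $R\otimes V^*$ lies in $\hbox{Ext}_R^2(L,E_0)$, which vanishes since $E_0$ has depth at least $3$. By lifting the extension to $R\otimes V$ we see that the difference has the form $\beta b+\delta\alpha$. The proof of Theorem \ref{main} is complete.\epf

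\section{Applications}\label{sec6}

\subsection{Vector multiplets and supergravities}
By (\ref{cr}) the contribution of one Majorana field to $(c_1,c_2,c_3)$ is
\begin{equation}\label{table}
 \left(\tfrac12,\,-\tfrac1{32},\,\tfrac1{256}\right)\hbox{ for spin }\tfrac12,\qquad
 \left(\tfrac92,\,\tfrac{15}{32},\,-\tfrac7{256}\right)\hbox{ for spin }\tfrac32 .
\end{equation}
We say that $N'\leq N$ supersymmetries \emph{can be closed} if the theory has a completion after restricting $S$ to $(\C^2)^{N'}$. This restriction does not change $\chi$, so Theorem \ref{main} also gives the largest possible $N'$.

\begin{coro}
\begin{enumerate}
\item[(i)] Every massless theory with $N\leq2$ has an off-shell completion.
\item[(ii)] For $n$ copies of the $N=4$ Maxwell multiplet, three supersymmetries can be closed if and only if $8$ divides $n$, and all four if and only if $64$ divides $n$.
\item[(iii)] Linearized supergravity with $n$ vector multiplets has a completion if and only if $n\equiv3$ mod $8$ when $N=3$, and if and only if $n\equiv6$ mod $64$ when $N=4$.
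\item[(iv)] For linearized $N=8$ supergravity four supersymmetries can be closed, but not five. A sum of $m$ copies of it has a completion if and only if $2^{15}$ divides $m$.
\item[(v)] For every massless theory there is an integer $k$ such that the sum of $2^k$ copies has a completion.
\end{enumerate}
\end{coro}
\pf (i) There is no condition for $N=1$. For $N=2$ the space of states is a real module over the Clifford algebra of Euclidean $\R^4$, which is the algebra of $2\times2$ quaternionic matrices. Its dimension is thus a multiple of $8$. Half of it is fermionic, so the number of Majorana fields is even and $c_1=\frac12\sum n_j(2j)^2$ is an integer.

(ii) Here $n_{1/2}=4n$ and $(c_1,c_2,c_3)=(2n,-n/8,n/64)$. For $n=64$ Condition (b) is exhibited by
\[
 (s+2)^4(s^2-8s+20)=s^6-20s^4+240s^2+512s+320 .
\]

(iii) For $N=3$, $(n_{3/2},n_{1/2})=(3,1+4n)$ and (\ref{table}) gives $(c_1,c_2)=(14+2n,\frac{11-n}8)$. For $N=4$, $(n_{3/2},n_{1/2})=(4,4+4n)$ and $(c_1,c_2,c_3)=(20+2n,\frac{14-n}8,\frac{n-6}{64})$.

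(iv) Here $(n_{3/2},n_{1/2})=(8m,56m)$, the left hand side of (\ref{series}) is $16m(x+8)\sqrt{4+x}$ and
\[
 (c_1,\dots,c_7)=m\left(64,\ 2,\ 0,\ -\frac1{2^7},\ \frac1{2^9},\ -\frac7{2^{14}},\ \frac3{2^{15}}\right).
\]

(v) The Taylor coefficients of $\sqrt{4+x}$ belong to $\Z[\frac12]$. By (\ref{series}) so do the $c_r$, which are additive.\epf

\subsection{Higher dimensions}
The formulation found in (ii) is not the reduction of a covariant one in higher dimensions.

\begin{prop}
Let $5\leq d\leq10$ and $n\geq1$. The sum of $n$ free vector multiplets with sixteen supercharges on $\R^{1,d-1}$ has no $Spin(1,d-1)$-covariant off-shell completion.
\end{prop}
\pf We repeat the argument of Section \ref{sec4} with the subgroup $Spin(4)=SU(2)\times SU(2)$ of the stabilizer of a timelike momentum. Let $s_1,s_2$ be its two fundamental characters. The signature character $P(s_1,s_2)$ of a completion is divisible by the character $(s_1+2)^2(s_2+2)^2$ of the Fock space. The kinetic form of the gauginos is definite at rest and the auxiliary fermions cancel, so
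\[
 P(s_1,s_2)-P(-s_1,-s_2)=8n(s_1+s_2).
\]
At $(s_1,s_2)=(2,-2)$ both terms on the left vanish to second order, whereas the right hand side does not.\epf

\end{document}
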